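# Global Schubert schemes and local models are globally +-regular

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lourenço proved that the global Schubert schemes of twisted groups over $\mathbb Z[\zeta_e,t^{1/e}]$ are normal and flat with reduced fibres. We prove that they are globally $+$-regular, and that at Iwahori level they are Gorenstein Fano schemes with canonical singularities. We prove the same for parahoric local models in equal and mixed characteristic. In particular, mixed characteristic local models are pseudo-rational, as conjectured by Fakhruddin, Haines, Lourenço and Richarz.

## 1. Introduction

Let $G$ be a quasi-split reductive group over $\mathbb Q(t)$ as in [Lou, Hyp. 3.3.1]. Thus $G$ splits over $\mathbb Q(\zeta_e,t^{1/e})$, is residually split, and has an induced maximal torus. Assume that $G^{\rm der}$ is simply connected.

To a facet $\mathbf f$, Lourenço attaches a parahoric group scheme over $\mathbb Z[t]$ and Schubert schemes $\mathcal S_{\mathbf f,w}$ over $\mathbb Z$. For each dominant cocharacter $\mu$ he also defines a global Schubert scheme. It descends to
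$$R_e=\mathbb Z[\zeta_e][u],\qquad u^e=t,$$
as the closure $\mathcal X_{\mathbf f,\mu}$ of the generic Schubert variety in the Beilinson–Drinfeld Grassmannian. His main theorems [Lou, Th. 4.1.5 and 5.2.2] say the following.

- The schemes $\mathcal S_{\mathbf f,w}$ are geometrically normal and Cohen–Macaulay, with Frobenius split fibres modulo primes.
- The schemes $\mathcal X_{\mathbf f,\mu}$ are normal and flat, and their geometric fibres are the reduced admissible loci.

The analogues of $\mathcal X_{\mathbf f,\mu}$ over discrete valuation rings are the local models. Let $F$ be a complete discretely valued field with perfect residue field of characteristic $p>0$. Fix a reductive $F$-group, a parahoric model, and a conjugacy class $\mu$ of cocharacters with reflex field $E$. By a *local model* we mean any of the following normal projective $O_E$-schemes.

- For $\operatorname{char}F=p$: the seminormalized local model, for any group and any $\mu$ [Zhu, FHLR, GL, CL].
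- For $\operatorname{char}F=0$ and $\mu$ minuscule: the scheme representing the Scholze–Weinstein local model, for any group [AGLR, GL].
- For $\operatorname{char}F=0$ and any $\mu$: the model of [FHLR], which extends the constructions of Pappas–Zhu and Levin. It is defined when $p>2$ or the relative root system over $\breve F$ is reduced.

### Previously known results

Local models have reduced, Frobenius split special fibres [GL, CL]. They are Cohen–Macaulay by He–Schremmer–Yu [HSY], who completed the work of [He, HR, FHLR]. Seminormalized Schubert varieties over fields of characteristic $p$ are globally $F$-regular [Ca1, FHLR, CL].

In equal characteristic, local models are $F$-rational if $p>2$ or the relative root system is reduced [FHLR]. Cass [Ca2] proved strong $F$-regularity for split groups under mild hypotheses.

In mixed characteristic, [FHLR, Thm. 1.2] proves pseudo-rationality when the special fibre is irreducible. The general case is [FHLR, Conj. 5.20].

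The Gorenstein property at Iwahori level is known for unramified groups and minuscule $\mu$, by [He] and [BP]. Peng [Pe] reviews this and shows that the property usually fails at other levels, already for $\mathrm{GL}_n$.

### New results

Let $X$ be a normal integral excellent scheme with a dualizing complex, whose closed points have positive residue characteristic. Let $\Delta\ge0$ be a $\mathbb Q$-divisor. The pair $(X,\Delta)$ is *globally $+$-regular* [BMP+] if
$$\mathcal O_X\to f_*\mathcal O_Y(\lfloor f^*\Delta\rfloor)$$
splits for every finite surjection $f:Y\to X$ with $Y$ normal and integral. This implies that $X$ is Cohen–Macaulay and pseudo-rational.

**Theorem A.**

1. For every $\mathbf f$ and $\mu$, the scheme $\mathcal X_{\mathbf f,\mu}$ is globally $+$-regular, and hence pseudo-rational. If $\mathbf f$ is an alcove, it is Gorenstein with canonical singularities and ample anticanonical bundle.
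2. Every Schubert scheme $\mathcal S_{\mathbf f,w}$ is globally $+$-regular.

**Theorem B.** Let $M$ be the base change of a local model to the ring of integers of a finite extension of $E$, and let $M_s$ be its special fibre.

1. The pair $(M,cM_s)$ is globally $+$-regular for every rational $0\le c<1$. In particular $M$ is pseudo-rational, so [FHLR, Conj. 5.20] holds.
2. At Iwahori level, $M$ is Gorenstein with canonical singularities, $-K_M$ is ample, and $(M,M_s)$ is log canonical.

Theorem A(2) is a short consequence of known methods. The other statements come from the following theorem, which needs no group action on the family.

**Theorem C.** Let $A$ be an Iwahori admissible locus over an algebraically closed field $k$ of characteristic $p$, as in §3.1. Then $A$ is Gorenstein and $\omega_A^{-1}$ is ample.

Let $R$ be a complete regular local ring of positive dimension with residue field $k$. Let $X$ be any flat projective $R$-scheme with closed fibre $A$ and geometrically normal generic fibre. Then $X$ is Gorenstein, $\omega_{X/R}^{-1}$ is ample, and $X$ is globally $+$-regular. If $\dim R=1$, then $(X,cA)$ is globally $+$-regular for all rational $0\le c<1$.

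### Method

Since $A$ is reducible, inversion of adjunction does not apply to it directly. We construct a Cartier divisor $V$ on $X$ whose support is the union of all components of $A$ but one. We then apply inversion of adjunction to $(X,A-\varepsilon V)$ along the remaining component. This requires $-K_X$ to be Cartier and ample, which we deduce from an Euler characteristic computation.

Vertical Cartier divisors of this kind were constructed on tame local models by Pappas–Rapoport [PR]. Our construction is numerical and works for any deformation. The use of $+$-regular inversion of adjunction on Demazure varieties follows [CL]. We do not use the known Cohen–Macaulayness of local models, so it is reproved along the way.

## 2. Global +-regularity

We use three known results.

**(P1)** A globally $F$-regular pair over $k$ is globally $+$-regular [BMP+, §6]. A projective globally $F$-regular variety is Cohen–Macaulay, and nef line bundles on it have no higher cohomology. Global $F$-regularity passes to the target of a proper birational morphism of normal varieties. See [Sm, SS].

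**(P2)** If $(X,\Delta)$ is globally $+$-regular, so is $(X,\Delta')$ for $0\le\Delta'\le\Delta$. The local rings of $X$ are splinters, and they are Cohen–Macaulay and pseudo-rational. If $K_X+\Delta$ is $\mathbb Q$-Cartier, then $(X,\Delta)$ is klt. See [BMP+, §6, especially Prop. 6.10], which rests on [Bh].

**(P3) Inversion of adjunction** [BMP+, Cor. 7.5 and Lem. 6.27]. Let $X$ be normal, integral and projective over a complete noetherian local domain $R=H^0(X,\mathcal O_X)$ of residue characteristic $p$. Let $S$ be a normal prime divisor. Let $B\ge0$ be a $\mathbb Q$-divisor not containing $S$, such that $-(K_X+S+B)$ is $\mathbb Q$-Cartier and ample. If $(S,\operatorname{Diff}_S(B))$ is globally $+$-regular, then so is $(X,cS+B)$ for every rational $0\le c<1$.

Here $\operatorname{Diff}_S(B)$ is the different, so $(K_X+S+B)|_S\sim_{\mathbb Q}K_S+\operatorname{Diff}_S(B)$. The divisor $S$ need not be $\mathbb Q$-Cartier.

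**Lemma 2.1.** Let $S$ be a normal projective variety over $k$ that is Frobenius split compatibly with a reduced divisor $Z$. Suppose that $S\setminus Z$ is an affine space. Then $(S,B)$ is globally $F$-regular for every $\mathbb Q$-divisor $B$ supported on $Z$ with coefficients in $[0,1)$.

*Proof.* Put $q=p^n$. The $n$-th iterate of the splitting maps $F^n_*\mathcal O(-Z)$ into $\mathcal O(-Z)$. Twisting by $Z$ on the smooth locus shows that $\mathcal O\to F^n_*\mathcal O((q-1)Z)$ splits. For large $n$ we have $\lceil(q-1)B\rceil+Z\le(q-1)Z$. Since $S\setminus Z$ is globally $F$-regular, the criterion [SS, Thm. 3.9] applies. ∎

**Lemma 2.2.** Let $X$ be normal, integral and projective over an excellent regular domain $R=H^0(X,\mathcal O_X)$ whose closed points have positive residue characteristic. Fix $0\ne\varpi\in R$ and a rational $c\ge0$. Equip every scheme below with the divisor $c\operatorname{div}\varpi$.

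1. If $X'\to X$ is proper birational and $X'$ is globally $+$-regular, then so is $X$.
2. If $R\to R'$ is a faithfully flat map of such rings and $X'=X_{R'}$ is globally $+$-regular, then so is $X$.
3. If $X$ is globally $+$-regular, so is $X_{R_P}$ for every prime $P$ of positive residue characteristic. Conversely, it suffices to check the maximal ideals.

*Proof.* For a finite cover $f:Y\to X$, the required splitting exists exactly when evaluation at $1$,
$$\operatorname{Hom}\big(f_*\mathcal O_Y(\lfloor c\operatorname{div}\varpi\rfloor),\mathcal O_X\big)\to R,$$
is surjective. This map commutes with flat base change.

In (1) and (2), choose a normal integral finite cover $Y'$ of $X'$ that dominates $Y$. Pulling back functions sends $\mathcal O_Y(\lfloor c\operatorname{div}\varpi\rfloor)$ into $\mathcal O_{Y'}(\lfloor c\operatorname{div}\varpi\rfloor)$. Compose this with a splitting on $X'$. In (1), push forward to $X$. In (2), descend the surjectivity of evaluation.

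For (3), it remains to note that every normal finite cover of $X_{R_P}$ extends to one of $X$ by normalization. ∎

## 3. The admissible locus

### 3.1. Setting and known facts

Let $k$ be algebraically closed of characteristic $p$. We treat two cases together.

**(a)** The group is a reductive group over $k(\!(t)\!)$, or one of the pseudo-reductive specializations over $k(\!(t)\!)$ of the groups of [Lou]. The class $\mu$ is arbitrary. Then $A$ is the seminormalized $\mu$-admissible locus in the Iwahori affine flag variety. For the groups of [Lou], seminormalization changes nothing.

**(b)** The group is reductive over a complete discretely valued field of characteristic $0$ with residue field $k$, and $\mu$ is minuscule. Then $A$ is the canonical deperfection of the Iwahori admissible locus [AGLR, CL].

Fix a maximal split torus $T$ and an alcove $\mathbf a$ in its reduced apartment. The apartment is an affine space under the real span $\mathbb E$ of the coroots. Choose a rational inner product on $\mathbb E$ invariant under the finite Weyl group $W_0$.

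The class $\mu$ determines a $W_0$-orbit $\Lambda\subset\mathbb E$ and elements $t_\lambda$, for $\lambda\in\Lambda$, of the Iwahori–Weyl group. Here $t_\lambda$ acts by translation by $\lambda$. These elements lie in a single coset $\tau W_{\rm af}$, with $\ell(\tau)=0$, and have a common length $d$. Put
$$\operatorname{Adm}=\{w:\ w\le t_\lambda\text{ for some }\lambda\in\Lambda\}.$$
If $d=0$, then $A$ is a point and Theorem C is trivial. We assume $d\ge1$.

Write $I$ for the Iwahori subgroup of the perfect loop group and $P_s$ for the minimal parahoric attached to a simple reflection $s$. We use the following facts.

**(A1)** The scheme $A$ is reduced and projective. It is the disjoint union of cells $\mathbb A^{\ell(w)}$ indexed by $w\in\operatorname{Adm}$. The closure $S_w$ of the cell of $w$ is normal, and its boundary is $\partial S_w=\bigcup_{v<w}S_v$. The scheme $A$ is Frobenius split compatibly with all $S_w$. In particular, intersections of unions of Schubert varieties are reduced.

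**(A2)** Each reduced expression $w=\tau s_1\cdots s_n$ gives a Demazure resolution $\pi:D\to S_w$ with the following properties.

- There is a tower $D=D_n\to\cdots\to D_0=\operatorname{Spec}k$ of $\mathbb P^1$-bundles with sections. The perfection of $D_j$ is $P_{s_1}\times^I\cdots\times^IP_{s_j}/I$, and on perfections $\pi$ is $(g_i)\mapsto\tau g_1\cdots g_nI$.
- Let $Z_j=\{g_j\in I\}$ be the pullback of the $j$-th section, and put $Z=\sum Z_j$. Then $\pi$ maps $D\setminus Z$ isomorphically onto the open cell and maps $Z$ onto $\partial S_w$. The variety $D$ is split compatibly with $Z$.
- The curve $C_j=\bigcap_{i\ne j}Z_i$ is the flag variety of the reductive quotient attached to $P_{s_j}$. It maps isomorphically onto $S_{\tau s_j}$.

**(A3)** There is an ample class $L\in\operatorname{Pic}(A)_{\mathbb Q}$ of degree $1$ on every Schubert curve.

**(A4)** There is a flat projective scheme over a complete discrete valuation ring whose special fibre is $A$ and whose geometric generic fibre is a normalized Schubert variety in the affine Grassmannian of a split group.

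For the groups of [Lou], these facts are in [Lou, §§4.1–4.3 and Th. 5.2.2]. For (A4), specialize $u$ to a uniformizer of a discrete valuation ring of mixed characteristic. For reductive groups, see [FHLR, §§4–5], [AGLR, §3] and [HZ, Thm. 3.1]. The remaining groups and case (b) are covered by the results stated in [CL, §§1.2–1.4]. For reductive groups, the scheme in (A4) is the local model.

Write $A_\lambda=S_{t_\lambda}$. These are the irreducible components of $A$.

### 3.2. Codimension one

Let $r\in W_{\rm af}$ be a reflection with wall $H_r$. The reductive quotient at a general point of $H_r$ has semisimple rank one. Let $c(r)\in\mathbb E$ be its coroot that points to the side of $H_r$ containing $\mathbf a$.

The pairs $(H_r,\pm c(r))$ are permuted by the Iwahori–Weyl group. Recall that $wr<w$ exactly when $H_r$ separates $\mathbf a$ from $w^{-1}\mathbf a$.

Part (2) of the next lemma refines an observation of Haines [Ha, §8]. For part (3), compare [GL, §3].

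**Lemma 3.1.** Let $\lambda,\nu\in\Lambda$.

1. If $t_\lambda r<t_\lambda$, then $(\lambda,c(r))>0$. Every coroot $\gamma$ with $(\lambda,\gamma)>0$ is a positive multiple of such a $c(r)$.
2. Every $v\in\operatorname{Adm}$ of length $d-1$ lies below exactly two translations $t_\lambda,t_{\lambda'}$ with $\lambda,\lambda'\in\Lambda$. Writing $v=t_\lambda r=t_{\lambda'}r'$, we have $c(r')=-c(r)$.
3. The graph on $\Lambda$ whose edges are the pairs in (2) is connected.
4. If $(\lambda,c(r))\ge0$ whenever $t_\nu r<t_\nu$, then $\nu=\lambda$.

*Proof.* (1) The first assertion holds because $H_r$ separates $\mathbf a$ from $\mathbf a-\lambda$.

For the second, consider the strips cut out by the walls perpendicular to $\gamma$. Translation by $-\lambda$ preserves this set of walls and moves each strip in the direction $-\gamma$. So the first such wall met from $\mathbf a$ in that direction separates $\mathbf a$ from $\mathbf a-\lambda$.

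(2) Write $v=t_\lambda r<t_\lambda$, and let $\lambda'$ be the image of $\lambda$ under the linear part of $r$. By (1), $\lambda'\ne\lambda$. We have
$$v=rt_{\lambda'}=t_{\lambda'}r',\qquad r'=t_{\lambda'}^{-1}rt_{\lambda'}.$$
Comparing lengths gives $v<t_{\lambda'}$. Since $r'$ is conjugate to $r$ by a translation, $c(r')=\pm c(r)$. The sign is negative, because $(\lambda',c(r'))>0$ while $(\lambda',c(r))=-(\lambda,c(r))<0$.

Suppose also that $v=t_\nu r''<t_\nu$. Then $r''$ and $r$ have the same linear part, so $\nu\in\lambda+\mathbb Rc(r)$. As $|\nu|=|\lambda|$, this forces $\nu\in\{\lambda,\lambda'\}$.

(3) Identify $W_0$ with the stabilizer in $W_{\rm af}$ of a special vertex of $\mathbf a$. Let $s\in W_0$ be simple with $s\lambda\ne\lambda$. After exchanging $\lambda$ and $s\lambda$, we may assume $(\lambda,c(s))>0$. The proof of (1) shows that $t_\lambda s<t_\lambda$. This element has length $d-1$, so $\lambda$ and $s\lambda$ are adjacent.

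(4) By (1), no coroot pairs with $\lambda$ and $\nu$ with strictly opposite signs. So a closed Weyl chamber containing $\lambda+\nu$ contains both. They lie in the same $W_0$-orbit, so they are equal. ∎

By (2) and (A1), we have the scheme-theoretic equality
$$A_\lambda\cap\bigcup_{\nu\ne\lambda}A_\nu=\partial A_\lambda.\tag{3.1}$$

### 3.3. The line bundle $L$

The next lemma is standard in most cases; its last formula goes back to Ramanathan. We give a proof that works uniformly.

**Lemma 3.2.** We have $H^0(A,\mathcal O)=k$ and $H^i(A,\mathcal O)=0$ for $i>0$. The class $L$ is represented by a line bundle, unique up to isomorphism. Each $S_w$ is Cohen–Macaulay, satisfies $\chi(\mathcal O_{S_w})=1$, and has dualizing sheaf
$$\omega_{S_w}\cong\mathcal O_{S_w}(-\partial S_w)\otimes L^{-1}.\tag{3.2}$$

*Proof.* By Lemma 2.1, $S_w$ and $D$ are globally $F$-regular. So $S_w$ is Cohen–Macaulay and its structure sheaf has no higher cohomology.

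The $Z_j$ form a basis of $\operatorname{Pic}D$. We have $Z_j\cdot C_j=1$ and $Z_j\cdot C_i=0$ for $i>j$. Hence a class on $D$ is determined by its degrees on the $C_j$. Consequently a line bundle on $S_w$ is determined by its degrees on the Schubert curves.

By adjunction, $\Theta=\mathcal O_D(-K_D-Z)$ has degree $1$ on each $C_j$. Thus $\Theta=\pi^*L$ in $\operatorname{Pic}(D)_{\mathbb Q}$.

*We show that $\Theta$ descends to $S_w$.* Let $Y_j$ be the Stein factorization of $D\to D_j\times S_w$. Then $Y_n=D$ and $Y_0=S_w$. Each fibre of the birational morphism $g:Y_j\to Y_{j-1}$ maps finitely to a fibre of $D_j\to D_{j-1}$, so it has dimension at most one. By (P1), $H^1(Y_j,g^*H)=0$ for every ample $H$. Therefore $R^1g_*\mathcal O=0$.

Let $N$ be a line bundle on $Y_j$, some positive power of which comes from $S_w$. Let $\Phi$ be the fibre of $g$ over a closed point with ideal $\mathfrak m$. Since $R^2g_*=0$, we have $H^1(\Phi,\mathcal O)=0$. The bundle $N|_\Phi$ has degree zero on all curves, so it is trivial.

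The sheaves $N\otimes\mathfrak m^i\mathcal O_{Y_j}/\mathfrak m^{i+1}\mathcal O_{Y_j}$ are then quotients of sums of copies of $\mathcal O_\Phi$, so their $H^1$ vanishes. A trivializing section of $N|_\Phi$ therefore lifts to all thickenings of $\Phi$. By the theorem on formal functions, $N$ is trivial near $\Phi$. Hence $N$ descends to $Y_{j-1}$.

By descending induction on $j$, the bundle $\Theta$ descends to $S_w$. Pushing forward the divisor $K_D+Z$ gives (3.2) for the descended bundle.

*We now glue.* Suppose that $Y=Y'\cup Y''$, where all three are nonempty unions of Schubert varieties. Then $Y'\cap Y''$ is again such a union, with its reduced structure. All four schemes are connected. There is an exact sequence
$$0\to\mathcal O_Y\to\mathcal O_{Y'}\oplus\mathcal O_{Y''}\to\mathcal O_{Y'\cap Y''}\to0.$$
Its multiplicative analogue gives
$$\operatorname{Pic}Y=\operatorname{Pic}Y'\times_{\operatorname{Pic}(Y'\cap Y'')}\operatorname{Pic}Y''.$$
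Induction on the number of cells now shows that $\mathcal O_Y$ has no higher cohomology, that line bundles on $Y$ are determined by their degrees on Schubert curves, and that a bundle with all degrees $1$ exists. Take $Y=A$. ∎

**Lemma 3.3.** $\chi(A,L^{-1})=(-1)^d$.

*Proof.* Build $A$ by adding one cell at a time, in order of increasing length. By (A1), this filters $\mathcal O_A$ with quotients $\mathcal O_{S_w}(-\partial S_w)$. Lemma 3.2 and Serre duality give
$$\chi(A,L^{-1})=\sum_{w\in\operatorname{Adm}}\chi(\omega_{S_w})=\sum_{w\in\operatorname{Adm}}(-1)^{\ell(w)}.\tag{3.3}$$

The last sum depends only on the arrangement of walls and on $\Lambda$. The walls are those of the affine Weyl group of a reduced root system $\Sigma$, and $\Lambda$ is an orbit of coweights of $\Sigma$. The sum is multiplicative over the irreducible components of $\Sigma$. So we may evaluate it for a split simple adjoint group $H$ over a field of large positive characteristic, where (3.3) also holds.

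For $H$, the bundle $L$ has central charge equal to the dual Coxeter number $h^\vee$. Zhu's coherence theorem [Zhu, Thm. 2] gives
$$h^0(A,L^m)=h^0\big(\operatorname{Gr}_{\le\mu},\mathcal O(mh^\vee)\big)\qquad(m\ge1),$$
where $\mathcal O(1)$ has level one. The two Hilbert polynomials therefore agree, and
$$\chi(A,L^{-1})=\chi\big(\operatorname{Gr}_{\le\mu},\mathcal O(-h^\vee)\big).$$

It is well known that $\mathcal O(-h^\vee)$ is the dualizing sheaf of $\operatorname{Gr}_{\le\mu}$. We recall why. The open $L^+H_{\rm sc}$-orbit has complement of codimension at least two, and an equivariant line bundle on it is determined by its torus weight at $t^\mu$. The determinant of the tangent space there has weight $\sum_{\langle\alpha,\mu\rangle>0}\langle\alpha,\mu\rangle\alpha$. This is half the Killing form evaluated on $\mu$, which is also the weight of $\mathcal O(h^\vee)$.

Finally, $\operatorname{Gr}_{\le\mu}$ is Cohen–Macaulay of dimension $d$ with $\chi(\mathcal O)=1$. Serre duality gives the result. ∎

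### 3.4. Line bundles of level zero

A character $\xi$ of $T$ defines a character of $I$. Consider the line bundle on the perfect flag variety whose local sections are the functions satisfying $f(gb)=\xi(b)f(g)$ for $b\in I$. Perfection does not change $\operatorname{Pic}\otimes\mathbb Q$. So we obtain classes $L_\xi\in\operatorname{Pic}(A)_{\mathbb Q}$, depending linearly on $\xi\in X^*(T)_{\mathbb Q}$.

For a reduced expression $w=\tau s_1\cdots s_n$, put
$$r_j=s_n\cdots s_{j+1}s_js_{j+1}\cdots s_n.$$
These are exactly the reflections $r$ with $wr<w$. Moreover $c(r_j)=s_n\cdots s_{j+1}c(s_j)$, where the reflections act through their linear parts.

**Lemma 3.4.** On the Demazure variety we have Chevalley's formula
$$\pi^*L_\xi=\sum_j\langle\xi,c(r_j)\rangle Z_j\quad\text{in }\operatorname{Pic}(D)_{\mathbb Q}.\tag{3.4}$$
Moreover, $c_1(L_\xi)\cap[A]=0$ in the rational Chow group of $A$.

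*Proof.* Put $s=s_n$. On $I\dot sI$, consider the invertible function
$$b\dot sb'\mapsto(s\xi)(b)\,\xi(b').$$
On the perfection of $D_n\setminus Z_n$, it identifies $L_\xi$ with the pullback of $L_{s\xi}$ from $D_{n-1}$. So the difference of these classes on $D_n$ is a rational multiple of $Z_n$. Taking degrees on $C_n$ shows that the multiple is $\langle\xi,c(s)\rangle$. Formula (3.4) follows by induction on $n$.

Push (3.4) forward for each $w=t_\lambda$ and add. This gives
$$c_1(L_\xi)\cap[A]=\sum_{\lambda\in\Lambda}\ \sum_{r:\ \ell(t_\lambda r)=d-1}\langle\xi,c(r)\rangle\,[S_{t_\lambda r}].$$
By Lemma 3.1(2), the terms cancel in pairs. ∎

## 4. Deformations of the admissible locus

In Propositions 4.1–4.3, $O$ is a complete discrete valuation ring with residue field $k$, uniformizer $\varpi$ and fraction field $K$. The scheme $X$ is flat and projective over $O$, with special fibre $A$ and geometrically normal generic fibre.

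By Lemma 3.2 and cohomology and base change, $H^0(X,\mathcal O)=O$ and $H^i(X,\mathcal O)=0$ for $i>0$. So $X_K$ is geometrically integral of dimension $d$. Since $A$ is reduced, $X$ is normal and integral, and $\operatorname{div}\varpi=A=\sum_\nu A_\nu$.

Since $H^2(A,\mathcal O)=0$, every line bundle on $A$ lifts to $X$, by deformation theory and Grothendieck's existence theorem. Every lift of $L$ is ample.

**Proposition 4.1.** For each $\lambda\in\Lambda$ there is a Cartier divisor
$$V=\sum_{\nu\ne\lambda}m_\nu A_\nu$$
on $X$ with all $m_\nu>0$.

*Proof.* Choose $\xi$ whose restriction to $\mathbb E$ is a positive multiple of $(\lambda,-)$, and such that $L_\xi$ is represented by a line bundle. Lift this bundle to a bundle $N$ on $X$, and lift $L$ to $\mathcal L$.

By Lemma 3.4, the intersection numbers $N\cdot\mathcal L^{d-1}$ and, if $d\ge2$, $N^2\cdot\mathcal L^{d-2}$ vanish on $A$. By flatness they vanish on $X_{\bar K}$. The Hodge index theorem [Kl, Thm. 9.6.3] then says that a positive power of $N_{\bar K}$ is algebraically equivalent to zero. As $H^1(X_{\bar K},\mathcal O)=0$, this power is trivial on $X_{\bar K}$, and hence on $X_K$.

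After replacing $\xi$ by a positive multiple, we therefore have $N=\mathcal O(V)$ for a Cartier divisor $V=\sum_\nu m_\nu A_\nu$. Subtract a multiple of $\operatorname{div}\varpi$ so that $\min_\nu m_\nu=0$. Then $V$ is effective.

Suppose that $m_\nu=0$. Then $V$ pulls back to an effective Cartier divisor on a Demazure resolution of $A_\nu$. By (3.1), this pullback is supported on $Z$. Since the $Z_j$ form a basis of the Picard group, (3.4) shows that the pullback equals $\sum_j\langle\xi,c(r_j)\rangle Z_j$.

Thus $(\lambda,c(r))\ge0$ whenever $t_\nu r<t_\nu$. By Lemma 3.1(4), $\nu=\lambda$. So the minimum is attained exactly at $\lambda$. ∎

**Proposition 4.2.** Let $\mathcal L$ lift $L$, and suppose that $H^i(X_K,\mathcal L^{-1})=0$ for $i<d$. Then $\mathcal O_X(K_X)\cong\mathcal L^{-1}$.

*Proof.* *Step 1: the dualizing sheaf of $A$ in codimension one.* Let $U\subset A$ be the Gorenstein locus, which is open. It contains the cells of dimension $d$.

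Consider the generic point of $S_v$, where $\ell(v)=d-1$. By Lemma 3.1(2) and (A1), exactly two components pass through it. Both are normal and their intersection is reduced. The local ring of $A$ is therefore the fibre product of two discrete valuation rings over their common residue field. It is reduced of dimension one and embedding dimension two, so it is Gorenstein. Thus $A\setminus U$ has codimension at least two in $A$.

On $U$, the sheaf $\omega_{A_\nu}=\mathcal Hom(\mathcal O_{A_\nu},\omega_A)$ equals $\mathcal J\omega_A$, where $\mathcal J$ is the ideal of the union of the other components. By (3.1), this is $\omega_A|_{A_\nu}(-\partial A_\nu)$. Comparing with (3.2) gives
$$(\omega_A\otimes L)|_{A_\nu\cap U}\cong\mathcal O_{A_\nu\cap U}.\tag{4.1}$$

*Step 2: an effective divisor.* By flatness and Lemma 3.3, $\chi(X_K,\mathcal L^{-1})=(-1)^d$. The vanishing hypothesis then gives $h^d(X_K,\mathcal L^{-1})=1$. By duality, $\omega_{X_K}\otimes\mathcal L$ has a nonzero section.

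View it as a rational section on $X$ and multiply it by a suitable power of $\varpi$. We obtain an effective Weil divisor $\Gamma\sim K_X+\mathcal L$ that does not contain all components of $A$.

*Step 3: $\Gamma=0$.* In a neighbourhood of $U$, the morphism $X\to\operatorname{Spec}O$ is Gorenstein. There $\Gamma$ is Cartier, and $\mathcal O(\Gamma)$ restricts to $\omega_A\otimes L$ on $U$.

Suppose that $A_\nu\not\subset\Gamma$. By (4.1), the restriction of $\Gamma$ to $A_\nu\cap U$ is the divisor of a nonzero regular function. This function is constant, because $A_\nu$ is normal and projective and $A_\nu\setminus U$ has codimension at least two. Hence $\Gamma$ misses $A_\nu\cap U$.

In particular, $\Gamma$ contains no component adjacent to $A_\nu$. By Lemma 3.1(3), it contains no component of $A$ and misses all of $U$.

On the other hand, a horizontal prime divisor of $X$ is flat and projective over $O$. Its special fibre is nonempty of dimension $d-1$, so it meets $U$. Therefore $\Gamma=0$. ∎

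**Proposition 4.3.** Suppose that $\mathcal O_X(-K_X)$ is a line bundle $\mathcal L$ lifting $L$. Then $(X,cA)$ is globally $+$-regular for every rational $0\le c<1$.

*Proof.* Fix $\lambda$, put $S=A_\lambda$, and take $V$ from Proposition 4.1. By (3.1), $V|_S$ is an effective Cartier divisor with support exactly $\partial S$.

The divisor $K_X+A$ is Cartier, so $\operatorname{Diff}_S(A-S)$ is defined. It is supported on $\partial S$, because along the open cell $X$ is smooth over $O$ and $A=S$. By adjunction and (3.2),
$$K_S+\operatorname{Diff}_S(A-S)\sim_{\mathbb Q}-L|_S\sim K_S+\partial S.$$
So a positive multiple of $\operatorname{Diff}_S(A-S)-\partial S$ is the divisor of a rational function that is invertible on $S\setminus\partial S\cong\mathbb A^d$. Such a function is constant. Hence
$$\operatorname{Diff}_S(A-S)=\partial S.$$

For a rational $\varepsilon>0$, put
$$B=A-S-\varepsilon V=\sum_{\nu\ne\lambda}(1-\varepsilon m_\nu)A_\nu.$$
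If $\varepsilon$ is small enough, then:

- $B\ge c(A-S)$;
- $-(K_X+S+B)\sim_{\mathbb Q}\mathcal L+\varepsilon V$ is ample;
- $\operatorname{Diff}_S(B)=\partial S-\varepsilon V|_S$ has all coefficients in $[0,1)$.

By (A1) and Lemma 2.1, the pair $(S,\operatorname{Diff}_S(B))$ is globally $F$-regular. By (P1) and (P3), the pair $(X,cS+B)$ is globally $+$-regular. Since $cA\le cS+B$, we conclude by (P2). ∎

### Proof of Theorem C

*The scheme $A$.* First take for $X$ the scheme provided by (A4). Its geometric generic fibre is a normalized Schubert variety. In characteristic zero this variety has rational singularities. In characteristic $p$ it is Cohen–Macaulay and Frobenius split. In both cases, Kodaira vanishing gives the hypothesis of Proposition 4.2.

By Propositions 4.2 and 4.3, $X$ is globally $+$-regular and $\mathcal O_X(K_X)\cong\mathcal L^{-1}$. By (P2), $X$ is Cohen–Macaulay, and hence Gorenstein. It follows that
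$$A\text{ is Gorenstein and }\omega_A\cong L^{-1}.$$

*Arbitrary deformations.* Now let $X/R$ be as in the theorem. All closed points of $X$ lie on $A$. So $X$ is Gorenstein, and $\omega_{X/R}^{-1}$ is a lift of $L$, hence ample. If $\dim R=1$, Proposition 4.3 finishes the proof.

Suppose that $\dim R\ge2$, and argue by induction on $\dim R$. For a flat proper family, the conditions that a fibre be geometrically reduced or geometrically normal are open on the base. Thus all fibres of $X$ are geometrically reduced. Since the generic fibre is normal and $R$ is regular, $X$ is regular in codimension one. So $X$ is normal. It is integral because $H^0(X,\mathcal O)=R$.

Only finitely many height one primes of $R$ have a fibre that is not geometrically normal. Let $x_1,x_2$ be part of a regular system of parameters. The elements $x_1+x_2^n$, for $n\ge1$, generate distinct height one primes with regular quotients. Choose one of them, $x$, whose fibre is geometrically normal.

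By induction, the principal divisor $S=X_{R/(x)}$ is normal and globally $+$-regular. Its different is zero, and $-(K_X+S)$ is ample. By (P3), $X$ is globally $+$-regular. ∎

## 5. Proofs of Theorems A and B

### Proof of Theorem B

The scheme $M$ has geometrically reduced special fibre and geometrically normal generic fibre. So it is normal, and it stays normal after the base change below.

By Lemma 2.2(2), we may pass to the completed maximal unramified extension. The Gorenstein property and ampleness also descend from there. We may therefore assume that the residue field is algebraically closed.

Choose an Iwahori subgroup of the given parahoric, and let $M'$ be the corresponding local model. Its special fibre is a scheme $A$ as in §3.1, by [FHLR, Thms. 1.1 and 1.2] and [CL, §1.4]. So Theorem C applies to $M'$.

The change of level morphism $M'\to M$ is proper and is an isomorphism on generic fibres. Lemma 2.2(1) and (P2) now give part (1).

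At Iwahori level, Theorem C says that $M$ is Gorenstein and $-K_M$ is ample. By (P2), $(M,cM_s)$ is klt for every rational $0\le c<1$. Letting $c$ tend to $1$ shows that $(M,M_s)$ is log canonical. For $c=0$, the discrepancies are integers greater than $-1$, so $M$ has canonical singularities. ∎

**Corollary 5.1.** A scheme that is étale locally isomorphic to a local model has local rings that are splinters, and it is pseudo-rational. This applies to the integral models of Shimura varieties with parahoric level constructed in [KPZ].

*Proof.* The splinter property of noetherian local rings ascends along essentially étale maps [DT] and descends along faithfully flat maps. At points of residue characteristic $p$, pseudo-rationality then follows from (P2). At points of residue characteristic zero, the singularities are those of Schubert varieties, which are rational. ∎

### Proof of Theorem A(1)

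Let $\mathbf a$ be an alcove whose closure contains $\mathbf f$. The map $\mathcal X_{\mathbf a,\mu}\to\mathcal X_{\mathbf f,\mu}$ is a proper birational morphism of normal schemes. By Lemma 2.2(1), it suffices to treat $\mathcal X=\mathcal X_{\mathbf a,\mu}$. By Lemma 2.2(3), we may work over the local ring at a closed point $x$ of $\operatorname{Spec}R_e$.

Let $p$ be the residue characteristic of $x$. Choose a complete discrete valuation ring $O$ of characteristic zero, with uniformizer $\varpi$ and residue field $k=\overline{\mathbb F}_p$. Choose it together with a homomorphism $R_e\to O$ under which the closed point maps to $x$. Let $a\in O$ be the image of $u$.

*Suppose that $u$ vanishes at $x$.* Consider the $\mathbb Z[\zeta_e]$-algebra map
$$R_e\to O[\![z]\!],\qquad u\mapsto z.$$
It induces a faithfully flat map from $(R_e)_x$. By [Lou, Th. 5.2.2], the pullback of $\mathcal X$ is flat, its closed fibre is an admissible locus $A$, and its generic fibre is geometrically normal. Theorem C and Lemma 2.2(2) apply.

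*Suppose that $u$ does not vanish at $x$.* Then $a$ is a unit. Put $R=O[\![y,z]\!]$, and consider the two maps
$$\psi_1,\psi_2:R_e\to R,\qquad\psi_1(u)=a+z,\quad\psi_2(u)=y(a+z).$$
The map $\psi_2$ is injective and sends $u$ into the maximal ideal. So Theorem C applies to $\psi_2^*\mathcal X$. By Lemma 2.2(3), its conclusions persist over the localization $R'=R_{(\varpi,z)}$.

Loop rotation [Lou, Lem. 3.3.10] lifts the scaling action of $\mathbb G_m$ on $u$ to the Beilinson–Drinfeld Grassmannian over $\{u\ne0\}$. Since $\mathbb G_m$ is connected, this action preserves each Schubert stratum in characteristic zero. It therefore preserves the closure $\mathcal X|_{u\ne0}$.

Both $y$ and $a+z$ are units in $R'$. So rotation by $y$ gives an isomorphism
$$(\psi_1^*\mathcal X)_{R'}\cong(\psi_2^*\mathcal X)_{R'}.$$
The map $(R_e)_x\to R'$ induced by $\psi_1$ is flat and local. Lemma 2.2(2) therefore applies again.

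In both cases, the Gorenstein property and the ampleness of the anticanonical bundle descend along the same faithfully flat maps. Finally, $\mathcal X$ is klt by (P2) and has Cartier canonical class, so its singularities are canonical. ∎

### Proof of Theorem A(2)

By Lemma 2.2, we may work over $W(k)$ with $k=\overline{\mathbb F}_p$. Take $w$ minimal in its coset. The Demazure scheme $\mathcal D$ of a reduced expression of $w$ maps properly and birationally onto the normal scheme $\mathcal S_{\mathbf f,w}\otimes W(k)$. So it suffices to show that $\mathcal D$ is globally $+$-regular.

The scheme $\mathcal D$ is a tower of $\mathbb P^1$-bundles with sections. Let $\mathcal Z=\sum\mathcal Z_j$ be its boundary. Induction along the tower gives an ample divisor $H=\sum b_j\mathcal Z_j$ with all $b_j>0$.

The element $w$ lies in some admissible set. So the proof of Lemma 3.2 shows that $-(K_{\mathcal D}+\mathcal Z)$ restricts to the nef class $\pi^*L$ on the special fibre $D$.

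Put $B=\mathcal Z-\varepsilon H$ for a small rational $\varepsilon>0$. Then $-(K_{\mathcal D}+D+B)$ is ample, since its restriction to $D$ is ample. By Lemma 2.1, the pair $(D,B|_D)$ is globally $F$-regular. Now (P1), (P3) and (P2) show that $\mathcal D$ is globally $+$-regular. ∎
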